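\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\as}{\operatorname{as}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{On the Failure of Generic Regularity of the Free Boundary for Quasilinear Obstacle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
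\maketitle

\begin{abstract}
We show that Schaeffer's conjecture on the generic regularity of the free boundary is false for obstacle problems of $p$-Laplacian type. For every $1<p<\infty$ we construct, in large dimension, an operator $\Div a(\nabla u)$ that does not depend on $x$ and is as close as we wish to the $p$-Laplacian, together with smooth boundary data $g$, such that with constant forcing the free boundary is singular for all the data $g+s$, $s$ in an interval. More precisely: $i)$ for $1<p<2$ singular points are present for an open set of boundary data and forcing terms, in the uniform topology, and the coincidence set has positive density at them; $ii)$ for $p\geqslant2$, which includes uniformly elliptic operators, they are present for an open set of cylindrically symmetric boundary data. The Hausdorff dimension of these stable singular sets can be made arbitrarily large.
\end{abstract}

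\section{Introduction}

In \cite{C} Caffarelli proved that the free boundary of the obstacle problem for the Laplacian is a $C^1$ hypersurface near each point where the coincidence set has positive upper density. Singular points do occur, as the examples of Schaeffer \cite{S2} show, but Schaeffer conjectured in \cite{S1} that they are absent for generic data. Monneau \cite{M} proved this in the plane. Figalli, Ros-Oton and Serra \cite{FRS} proved that, along an increasing family of boundary data such as $g+s$, the singular set has zero $\mathcal H^{n-4}$-measure for a.e. $s$, which gives the conjecture for $n\leqslant4$.

Much less is known for operators of $p$-Laplacian type with a zero obstacle, since the gradient vanishes on the whole free boundary. Porosity was obtained by Karp, Kilpel\"ainen, Petrosyan and Shahgholian \cite{KKPS}. The finiteness of the $\mathcal H^{n-1}$-measure is due to Lee and Shahgholian \cite{LS} for $p>2$, and to Challal, Lyaghfouri and Rodrigues \cite{CLR} for a class containing all $1<p<\infty$. Challal, Lyaghfouri, Rodrigues and Teymurazyan \cite{CLRT} extended it to general operators $\Div a(x,\nabla u)$, and deduced that the free boundary is a countable union of $C^1$ pieces up to a set of null perimeter. For the $p$-Laplacian with $p>2$, Andersson \cite{A} proved $C^{1,\alpha}$ regularity near $\mathcal H^{n-1}$-a.e. free boundary point. For nonzero obstacles, Figalli, Krummel and Ros-Oton \cite{FKR} found free boundaries with a corner.

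These regularity results leave an exceptional set, and one would like to know whether a small change of the data removes it. We show that in the class of \cite{CLRT} it does not, even for operators independent of $x$ and arbitrarily close to the $p$-Laplacian. For $1<p<2$ we find an operator and a nonempty \emph{open} set of data $(f,g)$ all of whose free boundaries have singular points (Theorem \ref{t5.1}). For $p\geqslant2$ the same holds for $f\equiv1$ and an open set of cylindrically symmetric $g$ (Theorem \ref{t5.2}). For every $p$, including $p=2$, there is therefore a family $g+s$ that is singular for a whole interval of $s$. We know of no earlier example of this kind for an autonomous elliptic obstacle problem with constant forcing.

The mechanism is as follows. Write $x=(y,z)\in\R^k\times\R^m$. When $k$ is large, small perturbations of the solution $c|y|^{p/(p-1)}$ obey a heat equation in $z$, with a multiple of $|y|^2$ as time. A small change of the operator adds to this equation a prescribed Hamiltonian. We choose one that turns a quadratic saddle into a large number of smaller copies of itself, at finely spaced heights, and that damps the errors. A change in the height of the first saddle is then compensated by passing to a different copy. Repeating this at all scales produces a singular point.

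Several ingredients come from elsewhere. Filling an interval with critical values by a self-similar construction goes back to Whitney \cite{W}. Compensating an unstable parameter by a choice of branch is the idea of the blenders of Bonatti and D\'\i az \cite{BD}. Reading an equation off a function with injective gradient is a familiar source of counterexamples; see for instance \cite{MS}. Parabolic equations appear as limits of elliptic ones in high dimension in \cite{P} and \cite{Da}.

The construction has limits. The dimension is large and not explicit, the field $a$ is not a gradient, and we obtain nothing for the $p$-Laplacian itself. For $p\geqslant2$ we do not know whether the symmetry can be dropped.

Let $\Omega\subset\R^n$ be a bounded domain, $1<p<\infty$ and $q=p/(p-1)$. Let $f\in L^\infty(\Omega)$ be bounded below by a positive constant, and let $0\leqslant g\in W^{1,p}(\Omega)\cap C(\overline\Omega)$. We consider
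\begin{equation*}(P)\quad
\begin{cases}
\text{Find } u\in\mathbb K_g=\{v\geqslant0:\ v-g\in W_0^{1,p}(\Omega)\}\text{ such that}\\[2pt]
\displaystyle\int_\Omega\big(a(\nabla u)\cdot\nabla(v-u)+f(v-u)\big)\,dx\geqslant0\qquad\forall v\in\mathbb K_g.
\end{cases}
\end{equation*}
Put $a_p(\eta)=|\eta|^{p-2}\eta$. We assume that $a:\R^n\to\R^n$ is continuous, is smooth outside the origin, and satisfies
\begin{equation}\label{1.1}
a(0)=0,\qquad |Da(\eta)-Da_p(\eta)|\leqslant\sigma|\eta|^{p-2}\quad\text{for }\eta\neq0,
\end{equation}
in the operator norm, where $0<\sigma\leqslant\frac12\min(1,p-1)$. A point of the free boundary $\partial\{u>0\}\cap\Omega$ is called \emph{singular} if in no neighborhood of it the free boundary is a $C^1$ hypersurface.

\begin{remark}
Condition \eqref{1.1} implies the structural assumptions of \cite{CLRT} with $\kappa=0$. Hence, for Lipschitz $f$, all the free boundaries below have locally finite $\mathcal H^{n-1}$-measure.
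\end{remark}

Besides the weak comparison principle, we use the following facts. See \cite[Proposition 1.1, Lemma 3.1, Theorem 3.1]{CLRT}, and \cite{D}, \cite{T} for $i)$.

\begin{proposition}\label{p1.1}
Problem $(P)$ has a unique solution, and $\Div a(\nabla u)=f\chi_{\{u>0\}}$. Every bounded nonnegative solution of this equation satisfies:

$i)$ interior $C^{1,\alpha}$ estimates depending only on $n$, $p$, $\sup u$ and $\sup f$;

$ii)$ $\sup_{B_r(x)}u\geqslant c\,r^q$ if $x\in\overline{\{u>0\}}$ and $B_r(x)\subset\Omega$, where $c=c(n,p,\inf f)>0$.
\end{proposition}

In section 2 we construct the Hamiltonian, and in section 3 we show that it reproduces saddles in a stable way. In section 4 this property is transferred to an elliptic equation in large dimension. In section 5 we pass to the obstacle problem and prove the main results.

\section{A self-similar Hamiltonian}

In this section and the next we fix a number $\beta>2$ and an integer $\ell\geqslant1$, and set
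$$
L=\Big\lceil40\max\Big(1,\frac1{\beta-2}\Big)\Big\rceil,\qquad d_0=\lceil L\beta\rceil+2,\qquad d=d_0+L\ell,\qquad m=2d+1.
$$
Constants $C$ depend only on $\beta$ and $\ell$, and $N$ is an integer that is large in terms of them. We put
$$
\lambda=N^{-L},\quad\mu=\lambda^{\beta-2},\quad R=N^3,\quad\tau=N^{-34}\lambda^\beta,\quad t_1=N^{-2},\quad t_2=\lambda^2+\tau,
$$
so that $\lambda,\mu\leqslant N^{-40}$, and $I_1=[t_1-N^{-5},t_1]$, $I_2=[\lambda^2,t_2]$. We write $z=(z_0,z^+,z^-)\in\R\times\R^d\times\R^d$ and $K_\rho=(-\rho,\rho)^m$. The equation
\begin{equation}\label{2.1}
v_t+\Delta v+H(t,\nabla v)=0
\end{equation}
is solved in the direction of \emph{decreasing} $t$. Accordingly, we call $v$ caloric if $v_t+\Delta v=0$. The following functions are caloric:
\begin{align*}
Q&=\tfrac12N^5z_0^2+\tfrac12\big(|z^+|^2-|z^-|^2\big)-N^5t,\\
P&=\sum_{i=1}^d\Big[N^{-3}e^{N^2t}\big(\cos Nz_i^--N^{1-i}\sin Nz_i^-\big)+N^{-1-i}z_i^-\Big],\\
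U&=\tfrac12N^5z_0^2+|z^+|^2-(N^5+2d)t+P.
\end{align*}
The function $Q$ has one saddle, while $U$ has a lattice of saddles at different heights. Indeed, for $\bj\in\mathbb Z^d$,
\begin{equation}\label{2.2}
U(t,z+\zeta_\bj)=U(t,z)+c_\bj,\qquad\zeta_\bj=\Big(0,0,\frac{2\pi\bj}N\Big),\quad c_\bj=\frac{2\pi}{N^2}\sum_{i=1}^dj_iN^{-i}.
\end{equation}
The matrices $D^2U$ and $D^2Q$ are diagonal. In $[0,t_1]\times K_{1/(2N)}$ their corresponding diagonal entries have the same sign, and
\begin{equation}\label{2.3}
\frac1{3N}\leqslant|\partial_{ii}U|\leqslant N^5,\qquad|D^3U|\leqslant C,\qquad|\nabla U(t,0)|\leqslant Ct.
\end{equation}
The Hamiltonian below turns $Q$ into $U$, and then flattens each saddle of $U$ into $\mu Q$.

\begin{theorem}\label{t2.1}
There exists $H\in C^\infty((0,\infty)\times\R^m)$ with $H(t,0)=0$, $H=0$ for $t\geqslant t_1$, and
\begin{equation}\label{2.4}
H(\lambda^2t,\lambda^{\beta-1}\xi)=\lambda^{\beta-2}H(t,\xi)\qquad\text{for }0<t\leqslant1,
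\end{equation}
whose restriction to $\lambda^2\leqslant t\leqslant1$ has compact support in the interior of $(I_1\cup I_2)\times\R^m$, and which has the following properties, with constants $|\kappa_1|,|\kappa_2|\leqslant C$.

$i)$ The function $b_0(t)=\sup_\xi|H_\xi(t,\xi)|$ satisfies $\int_0^1b_0\leqslant CN^2$ and $\int_{I_2}b_0\leqslant N^{-13}$. Moreover $|H_\xi|+|H_{\xi\xi}|\leqslant N^C$ for $t\in I_2$.

$ii)$ There is a smooth solution $V$ of \eqref{2.1} in $[t_2,1]\times K_{2R}$ with $|V|\leqslant CN^{11}$, $V=Q$ for $t\geqslant t_1$, and
$$|V-U-\kappa_1|\leqslant e^{-N}\quad\text{in }[t_2,t_1/2]\times K_9.$$

$iii)$ There is a smooth solution $Z$ of \eqref{2.1} in $(\lambda^2/8,t_1/2)\times K_{N^{-9}}$ with $Z=U$ for $t\geqslant t_2$, $|Z|\leqslant CN^3$, $|\nabla Z-\nabla U|\leqslant CN^{-15}$, $|D^2Z|\leqslant N^5$, and
$$|Z-\mu Q-\kappa_2|+|\nabla Z-\mu\nabla Q|\leqslant e^{-N}\quad\text{in }(\lambda^2/8,\lambda^2]\times K_{5\lambda R}.$$
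\end{theorem}

Fix a smooth $\varphi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. To a compact interval $I$ we associate a smooth nonincreasing function $\chi(t)$, equal to $1$ near and below the left endpoint, equal to $0$ near and above the right endpoint, with $|\chi'|\leqslant2/|I|$. Both stages of the construction rest on the following lemma.

\begin{lemma}\label{l2.1}
Let $X$, $Y$ be caloric in $I\times\mathcal O$, with $\mathcal O\subset\R^m$ open, and let $W=X+\chi Y$. Assume that for $t\in I$ the map $\nabla W(t,\cdot)$ is a diffeomorphism of $\mathcal O$ onto a set containing $\overline B_{2\rho}$, with inverse $z(t,\cdot)$, and that $|(D^2W)^{-1}\nabla Y|\leqslant\omega(t)$. Then there are smooth functions $H(t,\xi)$ and $\kappa(t)$ such that $W+\kappa$ solves \eqref{2.1} wherever $|\nabla W|<\rho$. The function $H$ is supported in $\operatorname{supp}\chi'\times B_{2\rho}$, $\kappa$ vanishes at the right endpoint and is constant near both endpoints, and
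$$H(t,0)=0,\qquad|H_\xi|\leqslant C|\chi'|\,\omega,\qquad|\kappa|\leqslant\sup_{t\in I}|Y(t,z(t,0))|.$$
\end{lemma}

\begin{proof}
We have $W_t+\Delta W=\chi'Y$. Put $\widetilde H(t,\xi)=-\chi'(t)Y(t,z(t,\xi))$, so that $|\widetilde H_\xi|\leqslant|\chi'|\omega$. It suffices to take $H=\big(\widetilde H(t,\xi)-\widetilde H(t,0)\big)\varphi(|\xi|/\rho)$ and $\kappa'(t)=\widetilde H(t,0)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t2.1}.} \emph{Step 1: the interval $I_1$.} Let $\alpha$ be smooth and $1$-periodic, with mean value $1$, vanishing on $[1/2,1]$. Let $\theta\in C_c^\infty(\R)$ satisfy $\theta(s)=s^2/2$ for $|s|\leqslant20$. In the orthonormal coordinates $s_i^\pm=(z_i^+\pm z_i^-)/\sqrt2$ we have $\frac12(|z^+|^2-|z^-|^2)=\sum s_i^+s_i^-$. Define
$$
G_0=\sum_{i=1}^d\big[\alpha(N^2z_0)\theta(s_i^+)+\alpha(N^2z_0+\tfrac12)\theta(s_i^-)\big],\qquad G(t,\cdot)=e^{(t_1-t)\Delta}G_0,
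$$
and $W=Q+\chi(G+P)$, with $\chi$ associated to $I_1$.

The Hessian of $Q+\chi G_0$ in the variables $s_i^\pm$ consists of bounded $2\times2$ blocks. Each has determinant $-1$, because $\alpha(\cdot)\alpha(\cdot+\frac12)\equiv0$. For $t\in I_1$ we have $|D_s^2(G-G_0)|\leqslant N^{-5}\|\Delta D_s^2G_0\|_\infty\leqslant C/N$ and $|D^2P|\leqslant C/N$. Hence $|(D_s^2W)^{-1}|\leqslant C$. Since $\partial_{00}W\geqslant N^5-CN^4$ and $|D_s\partial_0W|\leqslant CN^2$, the Schur complement of $D_s^2W$ is at least $N^5/2$, and
$$|(D^2W)^{-1}|\leqslant C\quad\text{in }I_1\times\R^m.$$
By Hadamard's theorem, $\nabla W(t,\cdot)$ is a diffeomorphism of $\R^m$, and $|z(t,0)|\leqslant C|\nabla W(t,0)|\leqslant CN^2$.

We apply Lemma \ref{l2.1} with $\rho=N^9$ and $\omega=CN^2$. It gives $H$ on $I_1$, with $\int_{I_1}b_0\leqslant CN^2$ and $|\kappa|\leqslant C$. We put $V=W+\kappa$, extending $\kappa$ by constants. Note that $|\nabla W|\leqslant CN^8<\rho$ on $K_{2R}$.

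For $t\leqslant t_1/2$, the heat flow has damped the nonconstant Fourier modes of $\alpha(N^2z_0)$ by at least $e^{-N^2}$. By the Gaussian decay of the heat kernel we get, in $K_9$,
$$\big|G-\tfrac12(|z^+|^2+|z^-|^2)-2d(t_1-t)\big|\leqslant e^{-N}.$$
This is the estimate in $ii)$.

\emph{Step 2: the interval $I_2$.} Let $Y_0$ be the sum of functions of one coordinate determined by
$$\partial_{ii}Y_0=\varphi(N^{20}z_i)\,\partial_{ii}(\mu Q-U)(t_2,\cdot),\qquad Y_0=(\mu Q-U)(t_2,\cdot)\ \text{ in }K_{N^{-20}},$$
where $z_i$ now runs over all $m$ coordinates. Let $Y=e^{(t_2-t)\Delta}Y_0$ and $W=U+\chi Y$, with $\chi$ associated to $I_2$. By \eqref{2.3}, $|\nabla Y|\leqslant CN^{-15}$.

At $t=t_2$ the caloric function $\partial_{ii}(U+Y)$ is a convex combination of $\partial_{ii}U$ and $\mu\partial_{ii}Q$. So it is bounded by $N^5$, and in $I_2\times K_{1/(4N)}$ it has the sign of $\partial_{ii}Q$ and absolute value at least $\mu/2$. Therefore
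$$|\partial_{ii}W|\geqslant\frac{1-\chi}{3N}+\frac{\chi\mu}2\quad\text{in }I_2\times K_{1/(4N)}.$$
Each $\partial_iW$ depends only on $t$ and $z_i$. Thus $\nabla W(t,\cdot)$ maps $K_{1/(4N)}$ diffeomorphically onto a box, which contains $\overline B_{2N^{-3}}$ by \eqref{2.3}. Lemma \ref{l2.1} with $\rho=N^{-3}$ gives $H$ on $I_2$, with $|\kappa|\leqslant C$ and
$$\int_{I_2}b_0\leqslant CN^{-15}\int_0^1\frac{ds}{(1-s)/(3N)+s\mu/2}\leqslant CN^{-14}\log\frac1\mu\leqslant N^{-13}.$$
The bound $N^C$ in $i)$ holds because $1/\tau$, $1/\mu$ and the derivatives of $W$ and $Y$ up to third order are bounded by powers of $N$.

We put $Z=W+\kappa$, and note that $|\nabla W|\leqslant CN^{-4}<\rho$ in $I_2\times K_{N^{-9}}$. The caloric function $U+Y-\mu Q$ vanishes on $\{t_2\}\times K_{N^{-20}}$, and $t_2\leqslant2N^{-80}$. Gaussian decay gives the last estimate in $iii)$.

Finally we set $H=0$ for all other $t\geqslant\lambda^2$, and extend it by \eqref{2.4}. Then $b_0(\lambda^2t)=b_0(t)/\lambda$, so $\int_0^1b_0=(1-\lambda)^{-1}\int_{\lambda^2}^1b_0\leqslant CN^2$.\qed

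\section{A class of saddles reproduced by the parabolic equation}

Let $M=N^{12}$, $\delta=e^{-\sqrt N}$ and $\cC=(0,1)\times K_{2R}$. Define $c_0$ by
\begin{equation}\label{3.1}
c_0+\kappa_1+\kappa_2=\lambda^\beta c_0,
\end{equation}
and put $Q_0=Q+c_0$. We say that $v\in\cF(\vartheta,s)$ if, for some constant $c$ with $|c|\leqslant s$,
$$
\begin{cases}
|v|\leqslant\vartheta M&\text{in }\cC,\\
|v-Q_0-c|\leqslant\vartheta\delta&\text{in }\cC\cap\{t>1/2\}.
\end{cases}
$$
By \eqref{2.4}, equation \eqref{2.1} is invariant under the rescalings
$$T_\zeta v(t,z)=\lambda^{-\beta}v(\lambda^2t,\zeta+\lambda z).$$
A set is called $\rho$-separated if its points are at mutual distance at least $\rho$ in the maximum norm.

\begin{theorem}\label{t3.1}
Let $v\in\cF(1,N^{-2})$ be a weak solution of \eqref{2.1} in $\cC$. There is a $1/N$-separated set $\cE\subset K_8$ of $\lambda^{-\ell}$ points such that, for each $\zeta\in\cE$, the following estimates hold on $\mathcal S=[1/2,1]\times\overline K_{3R}$.

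$i)$ $|T_\zeta v-Q_0-c'|\leqslant\delta/8$ for a constant $c'$ with $|c'|\leqslant N^{-3}$.

$ii)$ If $|w|\leqslant1$ and $w_t+\Delta w+H_\xi(t,\nabla v)\cdot\nabla w=\frac{\beta-1}{2t}w$ in $\cC$, then $|T_\zeta(w-e_0t^{(\beta-1)/2})|\leqslant1/8$ for a constant $e_0$ with $|e_0|\leqslant C$.
\end{theorem}

Part $ii)$ will be used to treat perturbations without symmetry.

We call \emph{drift} a measurable field $\bb$ with $|\bb(t,z)|\leqslant b_0(t)$, and write $\cP=\partial_t+\Delta+\bb\cdot\nabla$. The difference $e$ of two solutions of \eqref{2.1} satisfies $\cP e=0$ for some drift. Weak solutions of $\cP e=0$ belong to $W^{2,1}_{s,\loc}$ for all $s<\infty$ and obey the maximum principle \cite{L}. The proof of the theorem requires two lemmas.

\begin{lemma}\label{l3.1}
Let $\cP e=0$ and $|e|\leqslant M_1$ in $[t',t'']\times(\bar z+K_\rho)$, and let $|e|\leqslant M_2$ for $t=t''$. Then for every $\omega>0$,
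$$|e(t',\bar z)|\leqslant M_2+2mM_1\exp\Big(\omega^2(t''-t')+\omega\int_{t'}^{t''}b_0-\omega\rho\Big).$$
\end{lemma}

\begin{proof}
The function $\Psi=2M_1\exp\big(\omega^2(t''-t)+\omega\int_t^{t''}b_0-\omega\rho\big)\sum_i\cosh\omega(z_i-\bar z_i)$ satisfies $\cP\Psi\leqslant0$, and $\Psi\geqslant M_1$ on the lateral boundary. Compare $\pm e$ with $M_2+\Psi$.
\end{proof}

The second lemma says that the flattening damps every error, except for a constant and a translation.

\begin{lemma}\label{l3.2}
Let $\cP e=0$ and $|e|\leqslant1$ in $(\lambda^2/8,t_1/2)\times K_{N^{-9}/2}$. Assume that
\begin{equation}\label{3.2}
|\bb-H_\xi(t,\nabla Z)|\leqslant1\quad\text{in }I_2\times K_{N^{-9}/4}.
\end{equation}
Then there are $e_0\in[-1,1]$ and $\be\in\R^m$, with $|\be|\leqslant CN^{10}$, such that
$$|e-e_0-\mu\,\be\cdot\nabla Q|\leqslant\lambda^\beta/N\quad\text{in }[\lambda^2/2,\lambda^2]\times K_{4\lambda R}.$$
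\end{lemma}

\begin{proof}
Write $\xi=\nabla Z$ and $\mathcal D=\{(t,z)\in I_2\times K_{N^{-9}/4}:|\xi|\leqslant N^{-11}\}$. By \eqref{2.3} and Theorem \ref{t2.1} $iii)$, $\mathcal D$ is a compact subset of $I_2\times K_{4N^{-10}}$.

Since $e$ is caloric for $t\geqslant t_2$, we have $|D^je(t_2,\cdot)|\leqslant CN^{9j}$ in $K_{N^{-9}/4}$ for $j=1,2$. By \eqref{2.3}, the inverse of $\nabla U(t_2,\cdot)$ is defined on $\overline B_{N^{-11}}$, with first and second derivatives bounded by $3N$ and $CN^3$. Taylor's formula in the variable $\xi$ gives $e_0$ and $\be$, with the stated bounds, such that
$$\tilde e:=e-e_0-\be\cdot\xi\quad\text{satisfies}\quad|\tilde e|\leqslant CN^{20}|\xi|^2\ \text{ on }\mathcal D\cap\{t=t_2\}.$$
Also $|\tilde e|\leqslant3$ in $\mathcal D$. Hence $|\tilde e|\leqslant3N^{22}|\xi|^2$ on the parabolic boundary of $\mathcal D$.

Differentiating the equation of $Z$ gives $\cP\xi=D^2Z\,(\bb-H_\xi(t,\nabla Z))$. So $|\cP\tilde e|\leqslant CN^{15}$ and $\cP|\xi|^2\leqslant CN^{10}$ in $\mathcal D$, and the maximum principle yields
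$$|\tilde e|\leqslant3N^{22}|\xi|^2+CN^{32}(t_2-t)\quad\text{in }\mathcal D.$$
On $\{\lambda^2\}\times K_{5\lambda R}$ we have $|\xi-\mu\nabla Q|\leqslant e^{-N}$ and $|\xi|\leqslant CN^8\mu\lambda$. This set therefore lies in $\mathcal D$, and on it
$$|e-e_0-\mu\,\be\cdot\nabla Q|\leqslant CN^{38}\mu\lambda^\beta+CN^{32}\tau+CN^{10}e^{-N}\leqslant CN^{-2}\lambda^\beta.$$
The function $e-e_0-\mu\,\be\cdot\nabla Q$ is caloric and bounded by $3$ in $[\lambda^2/2,\lambda^2]\times K_{5\lambda R}$. We conclude by Lemma \ref{l3.1} with $\omega=1/\lambda$ and $\rho=\lambda R$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t3.1}.} Let $c$ be the constant in the definition of $\cF(1,N^{-2})$. Expanding $-cN^2/2\pi\in(-1,1)$ in base $N$, we find integers $|j_i|<N$, $1\leqslant i\leqslant d_0$, with $|cN^2/2\pi+\sum_{i\leqslant d_0}j_iN^{-i}|\leqslant N^{-d_0}$. We let the remaining $L\ell$ digits be arbitrary in $\{0,\dots,N-1\}$. This gives $\lambda^{-\ell}$ vectors $\bj$, with $\zeta_\bj\in K_7$ and
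\begin{equation}\label{3.3}
|c+c_\bj|\leqslant4\pi N^{-2-d_0}\leqslant4\pi N^{-4}\lambda^\beta.
\end{equation}
Fix one of them and put
$$e(t,z)=\frac1{3\delta}\Big(v(t,\zeta_\bj+z)-Z(t,z)-(c_0+\kappa_1+c+c_\bj)\Big).$$

Apply Lemma \ref{l3.1} to $v-V-c_0-c$, with $t''=3/4$, $\omega=1$, $\rho=R$, $M_1=2M$ and $M_2=\delta$. Together with Theorem \ref{t2.1} $ii)$ and \eqref{2.2}, it gives $|e|\leqslant2/3$ in $[t_2,t_1/2)\times K_{N^{-9}}$. Apply it again to $e$, with $t''=t_2$, $\omega=N^{11}$, $\rho=N^{-9}/2$ and $M_1=M/\delta$. Since $\int_{I_2}b_0\leqslant N^{-13}$, we obtain
$$|e|\leqslant1\quad\text{in }(\lambda^2/8,t_1/2)\times K_{N^{-9}/2}.$$

The drift is bounded by $N^C$ in this set. Interior estimates on parabolic cylinders of radius $N^{-C}$ give $|\nabla e|\leqslant N^C$ in $I_2\times K_{N^{-9}/4}$. So the gradients of $v(t,\zeta_\bj+\cdot)$ and $Z$ differ there by at most $3\delta N^C$, while $|H_{\xi\xi}|\leqslant N^C$. Consequently \eqref{3.2} holds both for the drift in the equation of $e$ and for the drift $H_\xi(t,\nabla v(t,\zeta_\bj+\cdot))$.

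Let $e_0$, $\be$ be given by Lemma \ref{l3.2} for $e$. Put $h=3\delta\be$ and $\zeta=\zeta_\bj-h$, and note that $|h|\leqslant\lambda$. The points $\zeta$ form the set $\cE$. We have $Q+h\cdot\nabla Q=Q(t,z+h)-\frac12h\cdot D^2Qh$ and $\mu Q(\lambda^2t,\lambda z)=\lambda^\beta Q(t,z)$. Using Theorem \ref{t2.1} $iii)$ and \eqref{3.1}, we get on $\mathcal S$
$$|T_\zeta v-Q_0-c'|\leqslant\frac{3\delta}N+\lambda^{-\beta}e^{-N},\qquad c'=\lambda^{-\beta}\Big(c+c_\bj+3\delta e_0-\frac\mu2\,h\cdot D^2Qh\Big).$$
By \eqref{3.3}, this proves $i)$.

For $ii)$, the function $\psi=t^{(1-\beta)/2}w$ solves $\cP\psi=0$ with drift $H_\xi(t,\nabla v)$. It is bounded by $C$ at $t=1/2$, and by $N^C$ for $t>\lambda^2/8$. Lemma \ref{l3.1} with $\omega=1$ and $\rho=R$ gives $|\psi|\leqslant C$ in $(\lambda^2/8,1/2)\times K_9$. By Lemma \ref{l3.2} there is a constant $|e_0|\leqslant C$ with
$$|\psi-e_0|\leqslant CN^{18}\mu\lambda+C\lambda^\beta/N\leqslant\lambda/8\quad\text{in }[\lambda^2/2,\lambda^2]\times(\zeta_\bj+K_{4\lambda R}).$$
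Multiplying by $t^{(\beta-1)/2}\leqslant\lambda^{\beta-1}$ gives $ii)$.\qed

\section{An elliptic equation in large dimension}

From now on we take
$$\beta=q\quad\text{if }1<p<2,\qquad\beta=3\quad\text{if }p\geqslant2.$$
In both cases $\beta>2$ and $\beta\geqslant q$. A few more largeness conditions on $N$ appear in this section, all depending only on $p$ and $\ell$. We fix $N$ satisfying them, and then let $k$ be a large integer. Put $n=k+m$, $x=(y,z)\in\R^k\times\R^m$ and
$$r=|y|,\qquad\nu=\frac{k+2-q}2,\qquad t=\frac{r^2}{4(p-1)\nu},\qquad\cZ=\{x:\ t<1,\ z\in K_{2R}\}.$$
We call $\{y=0\}$ the \emph{axis}, and we call \emph{radial} the functions of $(t,z)$. The classes $\cF(\vartheta,s)$ are defined for functions on $\cZ$ by the same inequalities as before. We write
$$T^j_\zeta v(x)=\lambda^{-j\beta}v\big((0,\zeta)+\lambda^jx\big),\qquad\as(v)=\sup_{O\in O(k)}\ \sup_{\cZ}|v(Oy,z)-v(y,z)|.$$

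The function $u_0=r^q/q$ satisfies $a_p(\nabla u_0)=(y,0)$, so $\Delta_pu_0=k$. The linearization of $\Delta_p$ at $u_0$ is
$$\cL v=\Div\big(Da_p(\nabla u_0)\nabla v\big)=r^{2-q}\Big(\frac t\nu v_{tt}+v_t+\Delta_zv+\frac{q-1}{4\nu t}\Delta_Sv\Big),$$
where $\Delta_S$ is the Laplacian of $S^{k-1}$. We study the bounded weak solutions, off the axis, of
\begin{equation}\label{4.1}
\cL v+\Div\bh(y,\nabla_zv)=0,\qquad\bh(y,\xi)=\frac{r^{2-q}}{2\nu}H(t,\xi)\,(y,0).
\end{equation}
After division by $r^{2-q}$ this equation reads
\begin{equation}\label{4.2}
\Big(1+\frac t\nu\partial_t\Big)\big(v_t+H(t,\nabla_zv)\big)+\Delta_zv+\frac{q-1}{4\nu t}\Delta_Sv=0,
\end{equation}
and it is invariant under $T_\zeta^j$. By \eqref{2.4}, $\sqrt t\,b_0(t)$ is bounded. Hence for large $k$,
\begin{equation}\label{4.3}
|D_\xi\bh|\leqslant C(N,p)\,\nu^{-1/2}r^{2-q}\leqslant\tfrac12\sigma r^{2-q}.
\end{equation}

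\begin{remark}\label{r4.1}
By \eqref{4.3}, equation \eqref{4.1} is locally uniformly elliptic off the axis, so its solutions are smooth there, with interior estimates \cite{LU}. Solutions, differences of solutions, and solutions of the linearized equation satisfy linear equations in divergence form whose ellipticity is comparable to $r^{2-q}$. For large $k$ this is an $A_2$ weight for which the axis has zero capacity. Bounded solutions therefore extend across the axis, and their local H\"older norms are controlled by their weighted $L^2$ norms \cite{FKS}, \cite{HKM}. The constants depend on $k$.
\end{remark}

\begin{theorem}\label{t4.1}
If $k$ is large, there exist $J\geqslant1$ and $\delta_1\geqslant0$, with $\delta_1>0$ when $p<2$, such that the following holds. Let $v\in\cF(1,N^{-2})$ solve \eqref{4.1} in $\cZ$, with $\as(v)\leqslant\delta_1$. Then there is a $10R\lambda^J$-separated set $\cE\subset K_9$ of $\lambda^{-\ell J}$ points, and for each $\zeta\in\cE$ a vector $y_*\in\R^k$, equal to $0$ if $p\geqslant2$, such that
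$$\tilde v=T^J_\zeta\big(v-y_*\cdot\nabla_yu_0\big)\in\cF(\tfrac12,N^{-3}),\qquad\as(\tilde v)\leqslant\delta_1/2.$$
\end{theorem}

\subsection{Some auxiliary lemmas for radial solutions}

Given a drift $\bb$, we put
$$\cP_\nu w=\Big(1+\frac t\nu\partial_t\Big)(w_t+\bb\cdot\nabla w)+\Delta w$$
for functions of $(t,z)$, in the weak sense. Since $H(t,0)=0$, every radial solution of \eqref{4.2} satisfies $\cP_\nu v=0$ for some drift. The first lemma replaces Lemma \ref{l3.1}. Its proof must avoid differentiating $\bb$.

\begin{lemma}\label{l4.1}
Let $\nu$ be large, and let $\gamma,\gamma'\geqslant0$ satisfy $\gamma'(1+(\gamma'-1)/\nu)\leqslant\gamma$. Let $w$ be locally Lipschitz in $(0,1)\times(\bar z+K_R)$, with $\cP_\nu w\geqslant\gamma w/t$ in $\{w>0\}$. Assume that $w\leqslant M_1$, and that $w\leqslant M_2$ for $t>1/2$, where $M_1,M_2>0$. Then
$$w(t,\bar z)\leqslant M_2(2t)^{\gamma'}+M_1e^{-N}\quad\text{for }0<t<1.$$
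\end{lemma}

\begin{proof}
Take $\bar z=0$. Replacing $w$ by $(w-M_2(2t)^{\gamma'})^+$, we may assume that $\cP_\nu w\geqslant0$ everywhere and that $w=0$ for $t>1/2$.

The function $\sqrt t\,b_0(t)$ is continuous and periodic in $\log t$. Choose $b$ such that $\sqrt t\,b(t)$ is smooth and periodic in $\log t$, and $1\leqslant\sqrt t\,(b-b_0)\leqslant2$. Then $b\geqslant1$ and $\int_0^1b\leqslant CN^2$. With $C_1=C_1(m)\geqslant8$ to be chosen, let
$$\Psi=2M_1\exp\Big(C_1\int_t^1b-\frac R2\Big)\sum_i\cosh z_i.$$
Since $R=N^3$, we have $\Psi(t,0)\leqslant M_1e^{-N}$. So it suffices to show that $w\leqslant\phi:=\Psi+\varepsilon\log(1/t)$ for every $\varepsilon>0$.

If not, $w-\phi$ attains a positive maximum $\Theta$ at a point $(t_*,z_*)\in(0,1/2]\times\overline K_{R/2}$. Introduce variables $X=(s,z')$ in the unit ball of $\R^{m+1}$ by
$$t=t_*(1+s/\nu),\qquad z=z_*+\sqrt{t_*/\nu}\,z'.$$
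Then $\widehat\cP=(t_*/\nu)\cP_\nu$ has the form
$$\widehat\cP w=\Lambda\big(w_s+\hat\bb\cdot\nabla_{z'}w\big)+\Delta_{z'}w,\qquad\Lambda=1+(1+s/\nu)\partial_s,\quad\hat\bb=\sqrt{t_*/\nu}\,\bb.$$
As $\nu\to\infty$, uniformly in $(t_*,z_*)$, we have in this ball $\hat\bb=o(1)$, $\frac t\nu\Psi_{tt}=o(1)b\Psi$, and $b\Psi=(1+o(1))(b\Psi)(t_*,z_*)$. Put $\Gamma=(t_*/\nu)(b\Psi)(t_*,z_*)$. Since $\cP_\nu\log(1/t)\leqslant0$, we get
$$\widehat\cP\phi\leqslant-\tfrac12C_1\Gamma+\Lambda F_1,\qquad F_1=(t_*/\nu)\,\bb\cdot\nabla_z\Psi,\qquad|F_1|\leqslant2\Gamma.$$
Also $\widehat\cP|X|^2\leqslant2m+6+\Lambda(2\hat\bb\cdot z')$. Therefore
$$W=w-\phi-\Theta+\frac{C_1\Gamma}{4m+12}\big(1-|X|^2\big)$$
is nonpositive on the unit sphere and satisfies $\widehat\cP W\geqslant\Lambda F_2$ with $|F_2|\leqslant3\Gamma$. The operator $\widehat\cP$ is in divergence form, has no zero order term, and has structure constants depending only on $m$. By \cite[Theorem 8.16]{GT}, $W(0)\leqslant C(m)\Gamma$. This is false if $C_1>(4m+12)C(m)$.
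\end{proof}

\begin{lemma}\label{l4.2}
Let $\nu_i\to\infty$ and $\gamma_i\to\gamma$. Let $w_i$ be uniformly bounded solutions of $\cP_{\nu_i}w_i=\gamma_iw_i/t$ in $\cC$, with drifts $\bb_i$. Along a subsequence, $w_i\to w$ and $\nabla w_i\to\nabla w$ in $L^2_{\loc}(\cC)$, and
$$w_t+\Delta w+F=\gamma w/t,$$
where $F$ is the weak limit of $\bb_i\cdot\nabla w_i$. Moreover $w_i\to w$ locally uniformly in $I\times K_{2R}$ for each open interval $I\subset(0,1)$ on which $b_0=0$.
\end{lemma}

\begin{proof}
Omit the index and put $E=w_t+\bb\cdot\nabla w$. The equation is
$$\nu^{-1}(tE)_t+(1-\nu^{-1})E+\Delta w=\gamma w/t.$$
Testing with $\phi^2w$, where $\phi\in C_c^\infty(\cC)$, we get
\begin{equation}\label{4.4}
\begin{split}
\int\phi^2\Big(\frac t\nu w_t^2+|\nabla w|^2\Big)={}&\Big(1-\frac1\nu\Big)\int\big(\phi^2w\,\bb\cdot\nabla w-\phi\phi_tw^2\big)-\int2\phi w\nabla\phi\cdot\nabla w\\
&-\int\frac\gamma t\phi^2w^2-\frac1\nu\int t\big(\phi^2w_t\,\bb\cdot\nabla w+2\phi\phi_twE\big).
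\end{split}
\end{equation}
By Young's inequality, $\nabla w_i$ and $\nu_i^{-1/2}\partial_tw_i$ are bounded in $L^2_{\loc}$ in terms of local $L^2$ norms of $w_i$. In particular $E_i/\nu_i\to0$ in $L^2_{\loc}$.

Mollify $w_i+tE_i/\nu_i$ in $z$ at a fixed scale $\varepsilon$. By the equation, the resulting sequence is bounded in $H^1_{\loc}$. It differs from $w_i$ by $O(\varepsilon)+o(1)$ in $L^2_{\loc}$. Hence $(w_i)$ is precompact in $L^2_{\loc}$, and a limit $w$ solves the stated equation. The right hand side of \eqref{4.4} converges to $\int\phi^2|\nabla w|^2$, by the energy identity for that equation. So the gradients converge strongly.

Where $b_0=0$, all derivatives $\partial_z^\alpha w_i$ solve the same equation as $w_i$. By induction, $\partial_z^\alpha w_i$ and $\nu_i^{-1/2}\partial_t\partial_z^\alpha w_i$ are bounded in $L^2_{\loc}$. Testing their equation with $\phi^2\partial_t\partial_z^\alpha w_i$ shows that $\partial_t\partial_z^\alpha w_i$ is bounded in $L^2_{\loc}$ too. Sobolev's embedding gives equicontinuity.
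\end{proof}

We put $\gamma^{(j)}=\frac{q-1}{4\nu}j(j+k-2)$, which tends to $j(q-1)/2$ as $k\to\infty$. A direct computation shows that $t^{(q-1)/2}$ solves $\cP_\nu w=\gamma^{(1)}w/t$ for every drift.

\begin{lemma}\label{l4.3}
Let $k$ be large, and let $v\in\cF(1,N^{-2})$ be a radial solution of \eqref{4.1}. There is a $1/N$-separated set $\cE\subset K_8$ of $\lambda^{-\ell}$ points such that, for each $\zeta\in\cE$:

$i)$ $T_\zeta v\in\cF(\frac14,N^{-3})$.

\noindent If $p<2$, then with $\bb=H_\xi(t,\nabla v)$ we also have, for locally Lipschitz $w$ with $|w|\leqslant1$ in $\cC$:

$ii)$ if $\cP_\nu w=\gamma^{(1)}w/t$, then $|T_\zeta(w-e_0t^{(q-1)/2})|\leqslant1/2$ in $\cC$ for a constant $e_0$;

$iii)$ if $\cP_\nu w\geqslant\gamma^{(2)}w/t$ in $\{w>0\}$, then $T_\zeta w\leqslant1/2$ in $\cC$.
\end{lemma}

\begin{proof}
Statement $iii)$ holds for every $\zeta\in K_8$. Indeed $q>2$, so $\gamma'=(3q-2)/4<q-1$ is admissible in Lemma \ref{l4.1} for large $k$. That lemma gives $T_\zeta w\leqslant2^{\gamma'}\mu^{1/2}+\lambda^{-q}e^{-N}\leqslant1/2$.

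Suppose that no set $\cE$ satisfies $i)$ and $ii)$ for some solutions $v_i$, with $k_i\to\infty$. By Lemma \ref{l4.2}, we may assume that $v_i$ converges to a solution $v\in\cF(1,N^{-2})$ of \eqref{2.1}. Let $\cE$ be given by Theorem \ref{t3.1} for $v$, and let $\zeta\in\cE$. Since $b_0$ vanishes near $[\lambda^2/2,\lambda^2]$, we have $T_\zeta v_i\to T_\zeta v$ uniformly on $\mathcal S$. So for large $i$,
$$|T_\zeta v_i-Q_0-c'|\leqslant\delta/4\quad\text{and}\quad|T_\zeta v_i|\leqslant CN^{11}\quad\text{on }\mathcal S.$$
Lemma \ref{l4.1}, applied to $\pm T_\zeta v_i$ with $\gamma=\gamma'=0$, gives
$$|T_\zeta v_i|\leqslant CN^{11}+M\lambda^{-\beta}e^{-N}\leqslant M/4\quad\text{in }\cC.$$
Thus $i)$ holds for large $i$.

So $p<2$ and, along a subsequence, $ii)$ fails for a fixed $\zeta\in\cE$ and some functions $w_i$. The drifts $H_\xi(t,\nabla v_i)$ converge in $L^2_{\loc}$ to $H_\xi(t,\nabla v)$. By Lemma \ref{l4.2}, a subsequence of $w_i$ converges to a function $w$ as in Theorem \ref{t3.1} $ii)$. With the constant $e_0$ given there, $|T_\zeta(w_i-e_0t^{(q-1)/2})|\leqslant1/4$ on $\mathcal S$ for large $i$. Lemma \ref{l4.1} with $\gamma'=0$ then gives the bound $1/4+C\lambda^{-q}e^{-N}\leqslant1/2$ in $\cC$, a contradiction.
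\end{proof}

\subsection{Solutions without symmetry for $1<p<2$}

Now $k$ is fixed. The constants that depend on $k$ will be absorbed by iterating Lemma \ref{l4.3} many times.

\medskip\noindent\emph{Proof of Theorem \ref{t4.1}.} For $p\geqslant2$ we take $J=1$ and $\delta_1=0$, and use Lemma \ref{l4.3} $i)$.

Let $p<2$, and let $J$ be chosen as below. Suppose that for each $i$ the assertion with $\delta_1=1/i$ fails for some $v_i$. By Remark \ref{r4.1}, a subsequence converges to a radial solution $v\in\cF(1,N^{-2})$, locally uniformly in $\cZ$ and in $C^1_{\loc}$ off the axis.

The functions $i\,(v_i(y,z)-v_i(Oy,z))$ are bounded by $1$. They solve linear equations as in Remark \ref{r4.1}, whose coefficients converge to those of the linearization of \eqref{4.1} at $v$, locally uniformly off the axis and uniformly in $O$. Let $w_i$ be their average over $O\in O(k)$, so that $v_i-w_i/i$ is radial. By the H\"older and Caccioppoli estimates, a subsequence of $w_i$ converges locally uniformly in $\cZ$ to a function $w$. It has zero spherical means and satisfies
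\begin{equation}\label{4.5}
|w|\leqslant1,\qquad\cP_\nu w+\frac{q-1}{4\nu t}\Delta_Sw=0,\qquad\bb=H_\xi(t,\nabla v).
\end{equation}

Write $w=\sum_{j=1}^kw^j(t,z)\,y_j/r+w^\perp$, where $w^\perp$ contains only spherical harmonics of degree at least two. The coefficients of \eqref{4.5} are radial, so $\cP_\nu w^j=\gamma^{(1)}w^j/t$. Let $\varrho(t,z)$ be the norm of $w^\perp$ in $L^2(S^{k-1})$. Since $\cP_\nu$ is elliptic and the norm is convex, we have in $\{\varrho>0\}$
$$\cP_\nu\varrho\geqslant\varrho^{-1}\langle w^\perp,\cP_\nu w^\perp\rangle\geqslant\gamma^{(2)}\varrho/t.$$

Apply Lemma \ref{l4.3} to $v$, then to each $T_{\zeta_1}v$, and so on, $J$ times. This gives $\lambda^{-\ell J}$ points $\zeta=\zeta_1+\lambda\zeta_2+\dots+\lambda^{J-1}\zeta_J\in K_9$, with $T^J_\zeta v\in\cF(\frac14,N^{-3})$. They are separated by $\lambda^{J-1}/(2N)\geqslant10R\lambda^J$.

Fix one of them, and let $\zeta'$ be the sum of its first $J-1$ terms. Note that $t^{(q-1)/2}y_j/r$ is a multiple of $\partial_{y_j}u_0$. Iterating $ii)$ and $iii)$, we find $y_0\in\R^k$ such that
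$$\sup_{(t,z)\in\cC}\big\|T^{J-1}_{\zeta'}(w-y_0\cdot\nabla_yu_0)\big\|_{L^2(S^{k-1})}\leqslant C(k)2^{-J}.$$
This function is a bounded solution of the equation linearized at $T^{J-1}_{\zeta'}v$. By Remark \ref{r4.1},
$$\sup_\cZ\big|T^J_\zeta(w-y_0\cdot\nabla_yu_0)\big|\leqslant C(k,m,p,N)2^{-J}.$$
The constant does not depend on $J$ or on the sequence, so we can choose $J$ in advance to make the right hand side at most $1/8$. For large $i$, the function $\tilde v=T^J_\zeta(v_i-i^{-1}y_0\cdot\nabla_yu_0)$ then belongs to $\cF(\frac12,N^{-3})$ and satisfies $\as(\tilde v)\leqslant1/(2i)$. This holds for all the points $\zeta$, contrary to the choice of $v_i$.\qed

\section{Stable singularities of the free boundary}

We can now state the main results. In both, $\sigma$ is as in \eqref{1.1} and may be arbitrarily small, and $\ell\geqslant1$ is an arbitrary integer.

\begin{theorem}\label{t5.1}
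Let $1<p<2$. There exist a dimension $n$, a field $a$ satisfying \eqref{1.1}, a positive function $g_0\in C^\infty(\overline B_1)$ and $s_0>0$ with the following property. Whenever
$$\|f-1\|_{L^\infty(B_1)}+\|g-g_0\|_{L^\infty(\partial B_1)}<s_0,$$
the free boundary of the solution of $(P)$ in $B_1$ contains a compact set $\Sigma$ of singular points with $\mathcal H^\ell(\Sigma)>0$. At every $x\in\Sigma$,
\begin{equation}\label{5.1}
0<\liminf_{\rho\to0}\frac{|\{u=0\}\cap B_\rho(x)|}{|B_\rho|}\leqslant\limsup_{\rho\to0}\frac{|\{u=0\}\cap B_\rho(x)|}{|B_\rho|}\leqslant\sigma.
\end{equation}
\end{theorem}

\begin{theorem}\label{t5.2}
Let $p\geqslant2$. There exist $n=k+m$, a field $a$ satisfying \eqref{1.1}, a positive function $g_0\in C^\infty(\overline B_1)$ depending only on $(|y|,z)$, and $s_0>0$ with the following property. Whenever $f\equiv1$, $g$ depends only on $(|y|,z)$ and $\|g-g_0\|_{L^\infty(\partial B_1)}<s_0$, the free boundary of the solution of $(P)$ in $B_1$ contains a compact set $\Sigma$ of singular points with $\mathcal H^\ell(\Sigma)>0$.
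\end{theorem}

\begin{corollary}
For every $1<p<\infty$ there exist $n$, a field $a$ satisfying \eqref{1.1}, a smooth $g_0>0$ and $s_0>0$ such that the solution of
$$\Div a(\nabla u)=\chi_{\{u>0\}},\quad u\geqslant0\ \text{ in }B_1,\qquad u=g_0+s\ \text{ on }\partial B_1$$
has singular free boundary points for every $s\in[0,s_0)$.
\end{corollary}

\subsection{A class of solutions on a cylinder}

It is convenient to work with $f$ close to $k$. Replacing $u$ by $k^{1-q}u$ and $a(\eta)$ by $k^{-1}a(k^{q-1}\eta)$ brings $f$ close to $1$ and preserves \eqref{1.1}. We fix $k$ so that Theorem \ref{t4.1} and \eqref{4.3} hold, $k>q+2$, and $2^{1-\nu/2}M\leqslant\delta$. Constants may now depend on all the parameters fixed so far.

For $\eta=(\eta',\eta'')\in\R^k\times\R^m$ put $y(\eta)=|\eta'|^{p-2}\eta'$ and, with $\bh(0,\cdot)=0$,
\begin{equation}\label{5.2}
a^\epsilon(\eta)=a_p(\eta)+\epsilon\,\bh\big(y(\eta),\eta''/\epsilon\big).
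\end{equation}
Let $\mathcal A_\epsilon$ be the set of fields that satisfy \eqref{1.1} and agree with $a^\epsilon$ wherever $t(y(\eta))\leqslant1$. By \eqref{2.4},
\begin{equation}\label{5.3}
a\in\mathcal A_\epsilon\quad\Longrightarrow\quad\lambda^{-1}a(\lambda^{q-1}\,\cdot\,)\in\mathcal A_{\epsilon\lambda^{\beta-q}}.
\end{equation}
We say that $u\in\mathcal G_\epsilon(\vartheta)$ if, with $v=(u-u_0)/\epsilon$,
$$
\begin{cases}
u\geqslant0,\ \ \Div a(\nabla u)=f\chi_{\{u>0\}}\text{ in }\cZ,\text{ for some }a\in\mathcal A_\epsilon\text{ and }|f-k|\leqslant\epsilon^2,\\
v\in\cF(\vartheta,N^{-3}),\\
\text{if }p<2:\ \ |v(Oy,z)-v(y,z)|\leqslant\vartheta\delta_1\text{ for }O\in O(k),\ |y|\geqslant\epsilon^{1/(2q)},\\
\text{if }p\geqslant2:\ \ u\text{ is radial and }f\equiv k.
\end{cases}
$$

\begin{lemma}\label{l5.1}
For small $\epsilon$ we have $a^\epsilon\in\mathcal A_\epsilon$, and $\mathcal G_\epsilon(1)$ contains a radial function with $a=a^\epsilon$ and $f\equiv k$.
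\end{lemma}

\begin{proof}
By \eqref{2.4}, $|H|+t|H_t|\leqslant Ct^{(\beta-2)/2}$, and $H$ vanishes unless $t<1$ and $|\xi|\leqslant Ct^{(\beta-1)/2}$. Recall that $\beta\geqslant q$, and that $|y(\eta)|^{2-q}=|\eta'|^{p-2}$. Hence $a^\epsilon-a_p$ is supported in the cone $|\eta''|\leqslant C\epsilon|\eta'|$, is smooth outside the origin, and satisfies
\begin{equation}\label{5.4}
|a^\epsilon-a_p|+|\eta'||D_{\eta'}(a^\epsilon-a_p)|\leqslant C\epsilon|\eta'|^{p-1}.
\end{equation}
Moreover $|D_{\eta''}(a^\epsilon-a_p)|\leqslant\frac12\sigma|\eta'|^{p-2}$ by \eqref{4.3}. This gives \eqref{1.1} for small $\epsilon$.

Solve $(P)$ in $\cZ$ with $a=a^\epsilon$, $f\equiv k$ and $g=(u_0+\epsilon Q_0)^+$. The solution is radial, by uniqueness. Since $\Div a^\epsilon(\nabla u_0)=k$ and $|Q_0|\leqslant M$, comparison with $u_0\pm\epsilon M$ gives $|v|\leqslant M$.

In $\{1/4<t<1\}$ we have $u>0$ for small $\epsilon$, $\cL Q_0=0$, and $\cL W<0$ for $W=2M(4t)^{-\nu/2}$. So for small $\epsilon$ the functions $u_0+\epsilon(Q_0\pm W)$ are a supersolution and a subsolution there; their gradients lie in the region where $a^\epsilon=a_p$. It follows that $|v-Q_0|\leqslant W$, and $W\leqslant\delta$ for $t>1/2$.
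\end{proof}

The next lemma shows that the obstacle, which acts only at distance $O(\epsilon^{1/q})$ from the axis, does not affect the limit equation.

\begin{lemma}\label{l5.2}
Let $\epsilon_i\to0$, $u_i\in\mathcal G_{\epsilon_i}(1)$ and $v_i=(u_i-u_0)/\epsilon_i$. A subsequence of $v_i$ converges, locally uniformly off the axis, to a solution $v\in\cF(1,N^{-3})$ of \eqref{4.1} with $\as(v)\leqslant\delta_1$. If $x_i=(y_i,z_i)\to(0,\bar z)\in\cZ$ and $c=v(0,\bar z)$, then:

$i)$ $v_i(x_i)\to c$, provided that $|y_i|\epsilon_i^{-1/q}\to\infty$;

$ii)$ $\limsup|v_i(x_i)|\leqslant|c|$ in all cases;

$iii)$ if $c<0$, then $u_i=0$ in $B_{\epsilon_i}(0,\bar z)$ for large $i$.
\end{lemma}

\begin{proof}
By Proposition \ref{p1.1}, $u_i\to u_0$ in $C^1_{\loc}(\cZ)$. On compact sets off the axis we have, for large $i$, $u_i>0$ and
$$\Div\Big(A_i\nabla v_i+\bh\big(y(\nabla u_i),\nabla_zv_i\big)\Big)=\frac{f_i-k}{\epsilon_i}\to0,$$
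where $A_i\to Da_p(\nabla u_0)$ and $y(\nabla u_i)\to y$ uniformly. As $\bh$ is locally bounded, $v_i$ is locally bounded in $H^1$ and in a H\"older space. Consequently $\cL v_i+\Div\bh(y,\nabla_zv_i)\to0$ in $H^{-1}_{\loc}$. This operator is strongly monotone by \eqref{4.3}. The Caccioppoli inequality for $v_i-v_j$ then shows that a locally uniformly convergent subsequence converges in $H^1_{\loc}$. Its limit has the stated properties, and is continuous in $\cZ$ by Remark \ref{r4.1}.

$i)$ Given $\varepsilon>0$, choose $s>0$ such that $|v-c|\leqslant\varepsilon$ for $r\leqslant s$, $|z-\bar z|\leqslant s$. Put $r_i=(\epsilon_i^{1/q}|y_i|)^{1/2}$, so that $r_i/|y_i|\to0$ and $\epsilon_ir_i^{-q}\to0$. For small $r_0<s$, consider
$$W=2\varepsilon+\frac{2M}{s^2}|z-\bar z|^2+(r_0-r)+2M\frac{r_i}r\quad\text{in }\Omega_i=\{r_i<r<r_0,\ |z-\bar z|<s\}.$$
For large $i$, $u_i>0$ in $\Omega_i$ and $|v_i-c|\leqslant W$ on $\partial\Omega_i$. Write $\omega=r+r_i/r$. Since $k>q+1$, for small $r_0$ we have
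$$\cL W\leqslant-C^{-1}r^{-q}\omega,\qquad r|\nabla W|+r^2|D^2W|\leqslant C\omega,$$
with $C$ independent of $r_0$ and $i$. The functions $u^\pm=u_0+\epsilon_i(c\pm W)$ therefore satisfy
$$\Div a^{\epsilon_i}(\nabla u^\pm)=k\pm\epsilon_i\cL W+O(\epsilon_i^2r^{-2q}\omega^2)+O(\epsilon_i).$$
The first error comes from the Taylor expansion of $a_p$. The second comes from \eqref{5.4}, because $\bh$ has only $y$-components and $\nabla_zW$ does not depend on $y$. For $r_0$ small and $i$ large, both errors and $|f_i-k|$ are dominated by $\epsilon_i|\cL W|$. By comparison, $|v_i-c|\leqslant W$ in $\Omega_i$. Hence $\limsup|v_i(x_i)-c|\leqslant2\varepsilon+r_0$, which proves $i)$.

$ii)$ and $iii)$. Put $\hat u_i(x)=\epsilon_i^{-1}u_i\big((0,z_i)+\epsilon_i^{1/q}x\big)$. By Proposition \ref{p1.1} and \eqref{5.4}, subsequences converge in $C^1_{\loc}(\R^n)$. Any limit $\hat u$ satisfies
\begin{equation}\label{5.5}
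\hat u\geqslant0,\qquad0\leqslant\Delta_p\hat u\leqslant k,\qquad\Delta_p\hat u=k\text{ in }\{\hat u>0\},\qquad\hat u-u_0\in L^\infty(\R^n).
\end{equation}
By $i)$ and a diagonal argument, $\hat u-u_0\to c$ as $r\to\infty$, uniformly in $z$.

These conditions determine $\hat u$. Indeed, let $u'$ and $u''$ both satisfy them, and let $\varepsilon>0$. For $\rho$ large and then $\theta>0$ small, $w=(u'-(1-\theta)u''-\varepsilon)^+$ vanishes on the boundary of the tube $\{r<\rho\}$. The gradients are bounded in the tube. Testing both equations with $we^{-\omega|z|}$ and using the monotonicity of $a_p$, we get
$$k\big(1-(1-\theta)^{p-1}\big)\int_{\{r<\rho\}}we^{-\omega|z|}\leqslant C(\rho)\,\omega\int_{\{r<\rho\}}we^{-\omega|z|}\qquad\text{for all }\omega>0.$$
So $w=0$ in the tube. Hence $u'\leqslant u''$, and equality follows by symmetry.

If $c\geqslant0$, we conclude that $\hat u=u_0+c$. If $c<0$, then $\hat u$ is the function of $r$ that vanishes for $r\leqslant\rho$ and has derivative $(r-\rho^kr^{1-k})^{q-1}$ for $r>\rho$, for a suitable $\rho>0$. Indeed, since $k>q$, for this function $\hat u-u_0$ decreases from $0$ to a fixed negative multiple of $\rho^q$. In both cases $|\hat u-u_0|\leqslant|c|$, which together with $i)$ gives $ii)$. If $c<0$, take $z_i=\bar z$. Then $\hat u_i\to0$ uniformly in $B_\rho$, so $\hat u_i=0$ in $B_{\rho/2}$ for large $i$, by Proposition \ref{p1.1} $ii)$. This gives $iii)$.
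\end{proof}

\begin{lemma}\label{l5.3}
There is $\epsilon_0>0$ such that, for $\epsilon\leqslant\epsilon_0$ and $u\in\mathcal G_\epsilon(1)$, the following hold.

$i)$ There are $\lambda^{-\ell J}$ points $x_*$, lying on the axis if $p\geqslant2$, such that the cylinders $x_*+2\lambda^J\cZ$ are disjoint and contained in $\frac12\cZ$, and
$$\tilde u(x)=\lambda^{-qJ}u(x_*+\lambda^Jx)\quad\text{belongs to }\mathcal G_{\tilde\epsilon}(\tfrac34),\qquad\tilde\epsilon=\epsilon\lambda^{J(\beta-q)}\leqslant\epsilon.$$

$ii)$ $u$ vanishes in a ball of radius $\epsilon$ contained in $\cZ$.
\end{lemma}

\begin{proof}
It suffices to prove the assertions for large $i$ along a sequence as in Lemma \ref{l5.2}. Apply Theorem \ref{t4.1} to the limit $v$. For each $\zeta\in\cE$ put $x_*=(-\epsilon_iy_*,\zeta)$. The statement about the cylinders follows from the separation of $\cE\subset K_9$.

The function $\tilde u_i$ solves an equation of the required form, by \eqref{5.3}. Here we use that $\tilde\epsilon=\epsilon$ if $p<2$, and that $f\equiv k$ if $p\geqslant2$. Since $u_0\in C^1$, we have uniformly in $\overline\cZ$
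$$\tilde v_i(x):=\frac{\tilde u_i-u_0}{\tilde\epsilon_i}(x)=\lambda^{-\beta J}\Big(v_i(x_*+\lambda^Jx)-y_*\cdot\nabla_yu_0(\lambda^Jx)\Big)+o(1).$$
By Lemma \ref{l5.2} $i)$, $\tilde v_i-\tilde v\to0$ uniformly on $\overline\cZ\cap\{|y|\geqslant\epsilon_i^{1/(2q)}\}$, with $\tilde v$ as in Theorem \ref{t4.1}. By Lemma \ref{l5.2} $ii)$, $\limsup\sup_\cZ|\tilde v_i|\leqslant\sup_\cZ|\tilde v|$. If $p\geqslant2$, then $\tilde u_i$ is radial. This proves $i)$.

For $ii)$, the solution $v+N^{-2}/2$ satisfies the second inequality defining $\cF(1,N^{-2})$, but we need room in the first one. We therefore use $v'=T^J_\zeta v$, for a fixed $\zeta\in\cE$. It differs from $\tilde v$ by a function of $y$ alone, which is annihilated by $\cL$ and vanishes on the axis. So $\tilde v$ solves \eqref{4.1}, and Theorem \ref{t4.1} applies to $\tilde v+N^{-2}/2\in\cF(1,N^{-2})$. It gives a point of the axis where $|\tilde v+N^{-2}/2|\leqslant M\lambda^{\beta J}<N^{-2}/2$. At this point $v'=\tilde v<0$. Hence $v$ is negative somewhere on the axis, and Lemma \ref{l5.2} $iii)$ applies.
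\end{proof}

\subsection{Construction of the singular set}

\noindent\emph{Proof of Theorems \ref{t5.1} and \ref{t5.2}.} Put $\Lambda=\lambda^J$, fix $\epsilon\leqslant\epsilon_0$ small, and take $a=a^\epsilon$.

\emph{Step 1: every $u\in\mathcal G_{\epsilon'}(1)$ with $\epsilon'\leqslant\epsilon$ has a singular set as claimed.} Iterating Lemma \ref{l5.3} $i)$, we obtain $\Lambda^{-\ell j}$ cylinders $\cZ_j=x_j+\Lambda^j\cZ$ of generation $j$, where $x_j=(y_j,z_j)$. They are at mutual distance at least $\Lambda^j$, and each contains $\Lambda^{-\ell}$ cylinders of the next generation in its concentric half. Let $\Sigma$ be the resulting Cantor set. The probability measure giving mass $\Lambda^{\ell j}$ to each $\cZ_j$ gives mass at most $C\rho^\ell$ to each ball of radius $\rho$. Hence $\mathcal H^\ell(\Sigma)>0$.

Let $\bar x=(\bar y,\bar z)\in\Sigma$, and let $\cZ_j$ be the cylinders containing it. Then $B_{\Lambda^j}(\bar x)\subset\cZ_j$ and
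$$\Big|u-\frac1q|y-y_j|^q\Big|\leqslant M\epsilon\Lambda^{jq}\quad\text{in }\cZ_j.$$
Letting $j\to\infty$ gives $u(\bar x)=0$. Moreover, every zero of $u$ in $\cZ_j$, including $\bar x$, satisfies $|y-y_j|\leqslant(qM\epsilon)^{1/q}\Lambda^j$. Therefore, near $\bar x$,
\begin{equation}\label{5.6}
\{u=0\}\subset\big\{|y-\bar y|\leqslant\omega|x-\bar x|\big\},\qquad\omega=2\Lambda^{-1}(qM\epsilon)^{1/q}.
\end{equation}
We take $\epsilon$ so small that $\omega<1/2$ and that this cone has density at most $\sigma$. Then $\bar x$ is a free boundary point. A $C^1$ hypersurface through $\bar x$ has a nonzero tangent vector in $\R^k\times\{0\}$, because $k\geqslant2$, so it cannot lie in the cone \eqref{5.6}. Thus $\bar x$ is singular.

If $p<2$, the parameter $\epsilon'$ is the same in all generations. By Lemma \ref{l5.3} $ii)$, $u$ vanishes in a ball of radius $\epsilon'\Lambda^j$ inside $\cZ_j$. With \eqref{5.6}, this gives \eqref{5.1}.

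\emph{Step 2: stability.} Let $u_*$ be the solution in Lemma \ref{l5.1}. Follow one chain of its cylinders until $\cZ_j\subset B_{1/2}(x_j)$. We have $\overline B_1(x_j)\subset\cZ$, and we translate so that $x_j=0$. If $p\geqslant2$, this translation is along the axis. For some $\epsilon'\leqslant\epsilon$,
$$\Lambda^{-jq}u_*(\Lambda^j\,\cdot\,)\in\mathcal G_{\epsilon'}(\tfrac34).$$
Let $u$ solve $(P)$ in $B_1$ with data $f$, $g$. If $p\geqslant2$ we assume that $f\equiv k$ and that $g$ is radial, so that $u$ is radial by uniqueness.

We claim that $\|u-u_*\|_{L^\infty(B_{1/2})}\to0$ as $\|f-k\|_{L^\infty(B_1)}+\|g-u_*\|_{L^\infty(\partial B_1)}\to0$. Indeed, by comparison, replacing $g$ by $u_*$ changes the solution by at most $\|g-u_*\|_{L^\infty(\partial B_1)}$. With boundary data $u_*$, the solution tends to $u_*$ in $W^{1,p}$ as $f\to k$, by monotonicity, and hence locally uniformly, by Proposition \ref{p1.1}.

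So for all data close enough to $(k,u_*)$ we have $\Lambda^{-jq}u(\Lambda^j\,\cdot\,)\in\mathcal G_{\epsilon'}(1)$, and Step 1 applies. It remains to choose a smooth positive $g_0$ uniformly close to $u_*$, radial if $p\geqslant2$, and to normalize $f$ as at the beginning of section 5.1.\qed

\begin{remark}
By \eqref{5.1}, for $p<2$ the set $\Sigma$ lies in the essential free boundary considered in \cite{CLRT}, and Caffarelli's density criterion fails for an open set of data. The condition $p<2$ enters through $2(q-1)>q$. Perturbations that tilt the axis or deform the cross section decay with homogeneity about $2(q-1)$, hence faster than the solution.
\end{remark}

\end{document}
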